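# Finite-time blow-up for the Boltzmann equation: hard spheres in dimensions four and higher, and polyatomic gases in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct solutions of the periodic Boltzmann equation that start from a smooth positive local Maxwellian and whose density becomes infinite in finite time. The result covers hard spheres in every dimension $d\ge4$, cutoff Maxwell molecules in every dimension $d\ge5$, and the three-dimensional Borgnakke–Larsen equation with hard-sphere rate and at least three internal degrees of freedom. The solutions follow smooth Euler implosions, which we construct by a complex-analytic argument without computer assistance.

## 1. Introduction

We study
$$Df:=\partial_tf+\sum_{i\le n}v_i\partial_{x_i}f=Q(f,f),\qquad x\in\mathbb T^n=(\mathbb R/2\pi\mathbb Z)^n,\quad v\in\mathbb R^\ell. \tag{1.1}$$
The symmetric bilinear operator $Q$ is defined by
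$$\int Q(f,g)\phi\,dv=\frac12\iint B\,f(v)g(v_*)\,\mathbb E\big[\phi(v')+\phi(v_*')-\phi(v)-\phi(v_*)\big]\,dv\,dv_*,$$
where $\mathbb E$ averages over the outcome of a collision. Let $0\le\gamma\le1$. We treat two models.

**(M) Monatomic gas.** Here $n=\ell=d\geq3$, $B=|v-v_*|^\gamma$, and $v',v_*'=\frac12(v+v_*\pm|v-v_*|\sigma)$. The direction $\sigma\in\mathbb S^{d-1}$ has a probability density $b(\cos\vartheta)$, positive almost everywhere, where $\vartheta$ is its angle with $v-v_*$. Hard spheres have $\gamma=1$ and $b\propto\sin^{3-d}(\vartheta/2)$. Cutoff Maxwell molecules have $\gamma=0$.

**(P) Polyatomic gas.** Here $n=3$, $\ell=3+\delta$ with $\delta\ge2$, and $v=(\bar v,\hat v)\in\mathbb R^3\times\mathbb R^\delta$. All functions depend on $\hat v$ only through the internal energy $|\hat v|^2/2$. Put $W=((\bar v-\bar v_*)/\sqrt2,\hat v,\hat v_*)$ and $B=|W|^\gamma$. A collision preserves $\bar v+\bar v_*$ and replaces $W$ by a uniformly distributed vector of the same length. This is the Borgnakke–Larsen model [3] with $\delta$ internal degrees of freedom and a rate that is a power of the collision energy.

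**Theorem 1.** *Consider (M) or (P), fix $q_\circ\ge0$, and assume*
$$(n-1)(\ell+\gamma-1)>(1+\sqrt\ell)^2. \tag{1.2}$$
*There are $r>1$, $t_0<0$ and a solution $f\ge0$ of (1.1) on $[t_0,0)$ with the following properties.*

1. *The datum $f(t_0)$ is a local Maxwellian with smooth bulk velocity and smooth, strictly positive density and temperature.*
2. *For every $j$, $\langle v\rangle^{q_\circ}\nabla_x^jf\in C([t_0,0);L^2_{x,v})$. In case (M), $f$ is $C^\infty$, and is Schwartz in $v$ locally uniformly in time. On each $[t_0,t_1]$ with $t_1<0$, it is the only nonnegative solution with this datum in $L^\infty_{t,x}L^1(\langle v\rangle^3dv)$.*
3. *For some $c_1,c_2>0$, as $t\uparrow0$,*
$$\int f(t,0,v)\,dv\sim c_1|t|^{-\ell(r-1)/r},\qquad \int|v|^2f(t,0,v)\,dv\sim c_2|t|^{-(\ell+2)(r-1)/r}.$$

Condition (1.2) holds in the following cases.

| Model | Space dimension | Range |
|---|---|---|
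| (M) | $d=4$ | $0<\gamma\le1$, including hard spheres |
| (M) | $d\ge5$ | $0\le\gamma\le1$, including hard spheres and Maxwell molecules |
| (P) | $3$ | $\gamma=1$ and $\delta\ge3$; every $\gamma\in[0,1]$ if $\delta\ge7$ |

For the three-dimensional monatomic gas, (1.2) reads $\gamma>\sqrt3$. We do not settle the three-dimensional monatomic hard-sphere problem.

The proof needs Euler implosions that were not available.

**Theorem 2.** *Let $n\ge3$, let $\ell\ge n$ be real, and put $\alpha_+=(n-1)/(1+\sqrt\ell)^2$. For a sequence $\alpha\uparrow\alpha_+$ there is a smooth radial solution $(U,\mathcal C)$ on $\mathbb R^n$ of*
$$\alpha U+(y+U)\cdot\nabla U+\ell\,\mathcal C\nabla\mathcal C=0,\qquad \alpha\mathcal C+(y+U)\cdot\nabla\mathcal C+\ell^{-1}\mathcal C\operatorname{div}U=0 \tag{1.3}$$
*such that:*

- *(a) $\mathcal C\asymp\langle y\rangle^{-\alpha}$ and $|\nabla^j(U,\mathcal C)|\lesssim_j\langle y\rangle^{-\alpha-j}$;*
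- *(b) $(y+U)\cdot y/|y|>\mathcal C$ for $|y|>1$;*
- *(c) $\mathfrak g:=\max_{|e|=1}(-e\cdot\nabla U\,e)+|\nabla\mathcal C|<1$ for $|y|\le1$.*

### Previous results

Nguyen, Yang and Yang [15] constructed self-similar solutions for cutoff Maxwell molecules that start from a point singularity. Recent preprints [16] report nonuniqueness for hard spheres with rough data. We address the question of whether singularities form from smooth data.

Bedrossian, Chen, Gualdani, Ji, Vicol and Yang [1] introduced the strategy of lifting an Euler implosion to a kinetic equation. They proved blow-up for the three-dimensional Landau equation with $\gamma\in(\sqrt3,2]$. Jiang, Shao, Wei, Zhang and Zhou [10] proved blow-up for the three-dimensional cutoff Boltzmann equation in the same range. These kernels are harder than hard spheres. Golding, Henderson and Silvestre [7] showed that the known smooth monatomic implosions in three dimensions cannot be lifted when $\gamma<\sqrt3$. To our knowledge, no blow-up from smooth, rapidly decaying data was known for any $\gamma\le1$, in any dimension.

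Merle, Raphaël, Rodnianski and Szeftel [13] constructed sequences of smooth Euler profiles for $\ell\ne n$ under a nondegeneracy condition, which holds for almost every $\ell$ when $n=2,3$. Sequences for $(n,\ell)=(3,5)$ and $(3,3)$ were obtained in [4] and [18]. Theorem 2 has no such condition and no exceptional values.

### Method

We use the phase portrait and the damping of high derivatives from [13]. The oscillation of analytic invariant curves near a degenerating node is studied in [11, 17]. Our new argument for Theorem 2 treats the mismatch between two invariant curves as a bounded holomorphic function on a half-plane. The Blaschke condition then replaces the nondegeneracy condition.

The kinetic part combines the macro–micro decomposition [12] with a splitting into a Gaussian part and a polynomial tail, in the spirit of [5, 8]. The tail weights are chosen so that transport costs no power of the velocity. This allows every $\gamma\in[0,1]$.

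## 2. Proof of Theorem 2

The notation of this section is local. Put $m=n-1$, $r=1+\alpha$, $R=|y|$ and $'=R\,d/dR$. Write
$$U=-wy,\qquad p=1-w,\qquad \mathcal C=Rp\sqrt{1+z},\qquad q=w',$$
and define
$$N=nw-\ell\alpha,\quad E=w(r-w)-Np=\alpha(w+\ell p)-mwp,\quad K=\frac Ep,\quad \bar q=\frac{\ell p-N}{\ell+1}.$$
Equations (1.3) become
$$\ell p\,\mathcal C'/\mathcal C=N+q,\qquad z(N+q)=K. \tag{2.1}$$
The first is equivalent to $z'=-\frac{2(\ell+1)(1+z)}{\ell p}(\bar q-q)$. Multiplying $(w',z')$ by $p^2z$ gives the polynomial field
$$\dot w=p(E-Npz),\qquad \dot z=2(1+z)\Big(\frac{\ell+1}{\ell}E-(N+p)pz\Big). \tag{2.2}$$
Differentiating the second equation of (2.1) along an orbit gives
$$z\frac{dq}{dw}=\Phi(w,q):=K_w-nz+\frac{2(\ell+1)}{\ell}\,\frac{N+q+K}{p}\,\frac{\bar q-q}{q},\qquad z=\frac K{N+q}. \tag{2.3}$$

For $0<\alpha<\alpha_+$, the quadratic $E$ has zeros $0<w_-<w_+<1$, which merge at $\alpha_+$. Let $w_0$ and $\bar w$ be the zeros of $N$ and $\bar q$. At $w_-$ the ratio $a=w/p$ is less than $\sqrt\ell$, and
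$$N/p=a(na+\ell)/(a+\ell)\in(0,\ell).$$
Hence $w_0<w_-<\bar w$.

The Jacobian of (2.2) at $(w_\pm,0)$ has determinant $-2p^2E_w(\ell+1)\bar q/\ell$. At $P=(w_-,0)$ its trace is negative, so $P$ is a sink.

### Step 1. The orbit from the origin

Put $\zeta=1/(1+z)$ and multiply (2.2) by $\zeta$. The point $(w,\zeta)=(w_0,0)$ is then a saddle with eigenvalues $-np^2$ and $2p^2$. Let $\Gamma$ be its unstable branch in $\zeta>0$. It depends analytically on $\alpha$, including at $\alpha=0$ and $\alpha=\alpha_+$. Along it,
$$N=\tfrac n{n+2}K\zeta+O(\zeta^2),\qquad q=\tfrac2{n+2}K\zeta+O(\zeta^2),\qquad \zeta'=2\zeta(1+O(\zeta)).$$
Thus $\zeta$ is an analytic function of $R^2$ with a simple zero. The profile given by $\Gamma$ is therefore smooth at $y=0$, with $\mathcal C(0)>0$.

For $0<\alpha\le\alpha_+$, the orbit starts in the region $\{w_0<w<w_-,\ 0<q<\bar q\}$, where $\dot w>0>\dot z$. This region lies between the nullclines $z=K/(N+\bar q)$ and $z=K/N$.

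Each nullcline is a rational function of degree two that tends to $+\infty$ at both ends of an interval containing $(w_0,1)$. Each is therefore decreasing on $(w_0,w_-)$. So the region is forward invariant, and $\Gamma$ is a graph over $(w_0,w_-)$ ending at $P$.

### Step 2. Solutions near $P$

Let $0<\alpha<\alpha_+$. On $(0,\bar q]$, the function $\Phi(w_-,\cdot)$ has negative derivative and goes from $+\infty$ to $K_w<0$. It is negative for $q\geq\bar q$. So it has exactly one positive zero $q_*$, and $q_*<\bar q$.

With $s=w_--w$, equation (2.3) takes the form
$$s\frac{dq}{ds}=G(s,q),\qquad G(0,q_*)=0,\qquad \beta:=G_q(0,q_*)>0,$$
with $G$ holomorphic. The sign of $\Phi$ shows that $q_\Gamma\to q_*$ as $s\downarrow0$.

Consider a solution that is close to $q_*$ at one small value of $s$. It continues to the sector $|\arg s|\le2\pi$, $0<|s|\ll1$, with $q-q_*=O(|s|^\kappa)$ for some $\kappa>0$. Indeed, the equation contracts along inward rays, and Gronwall's inequality controls rotation through a bounded angle.

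The difference $\Delta$ of two such solutions satisfies $s\,d\Delta/ds=(\beta+O(|s|^\kappa))\Delta$. Hence
$$\Delta=As^\beta(1+O(|s|^\kappa)), \tag{2.4}$$
where $A$ depends continuously on the data and on $\alpha$, and $A=0$ only if the solutions coincide.

Call $\alpha$ *regular* if $q_\Gamma$ is holomorphic at $s=0$. By the removable singularity theorem, this holds exactly when $q_\Gamma$ is single-valued around a small circle.

### Step 3. Property (c)

Put $\tilde q=\bar q-K/(2\ell+2)$. We claim that $q<\tilde q$ on $\Gamma$. This holds near $w_0$. Since $K=ms(w_+-w)/(1-w)$, we have
$$0<K\le ms,\qquad -K_w\ge K/s,\qquad (\ell+1)\bar q\ge(n+\ell)s.$$
It follows that $\tilde q>s$ and $N+\tilde q+K\le\ell p$.

At a point with $q=\tilde q$, the last term of $\Phi$ equals $(N+q+K)K/(\ell pq)$, which is less than $K/s$. Thus $dq/dw<-n\le d\tilde q/dw$ there, and the claim follows.

Since $q\ge0$, (2.1) gives
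$$\mathfrak g=w+q+\frac{(N+q)\sqrt{1+z}}{\ell}\le w+q+\frac{N+q+K/2}{\ell}=1-\frac{\ell+1}{\ell}(\tilde q-q)<1.$$
The inequality stays strict at both endpoints, where $q=0$ and $q=q_*$. Scaling $P$ to $R=1$ gives (c).

### Step 4. Regular values do not fill an interval

Locally, the regular values are the zeros of an analytic function of $\alpha$, namely the increment of $q_\Gamma$ around a fixed small circle. So if they contain an interval, every $\alpha\in(0,\alpha_+)$ is regular. We show that this fails as $\alpha\to0$.

Write $\Gamma$ as $w=w_-+z\phi(z)$, with $\phi<0$. By (2.2), $z\,d\phi/dz=G_1(z,\phi,\alpha)$, where $G_1$ is analytic near $0$ and
$$G_1(z,0,0)=0,\qquad G_1(0,\phi,0)=\phi\Big(\frac{m}{2+2m(1+1/\ell)\phi}-1\Big).$$
The last expression is negative for small $\phi<0$, because $m\ge2$.

Fix a small $\phi_0>0$. Then fix a small $\rho$ such that $G_1(z,-\phi_0,\alpha)<0$ for $0\le z\le\rho$ and small $\alpha$. At $\alpha=0$ the orbit $\Gamma$ is the line $w=0$. Hence $-\phi_0<\phi<0$ on all of $(0,\rho]$ when $\alpha>0$ is small, and $\phi$ continues boundedly once around each circle $|z|=\rho'\le\rho$.

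If these $\alpha$ were all regular, $w$ would be holomorphic on the fixed disc $|z|\le\rho$. The limit $w_1=\lim_{\alpha\to0}w/(\ell\alpha)$ exists uniformly on the boundary circle, so it would be holomorphic in the disc.

However, linearizing (2.2) gives $2\zeta(1-\zeta)\,dw_1/d\zeta=(\zeta-n)w_1+1$. Thus
$$w_1=\sum_{i\geq0} c_i\zeta^i,\qquad c_0=\frac1n,\qquad c_i=\frac{2i-1}{2i+n}c_{i-1}.$$
The coefficients are positive and the radius of convergence is one. By Pringsheim's theorem, $w_1$ is singular at $\zeta=1$, that is, at $z=0$. This is a contradiction.

### Step 5. Continuing a separatrix around $P$

Let $\alpha$ be close to $\alpha_+$. We introduce new variables.

- If $\ell>n$, put $w_s=w_+$, $X=w_s-w$ and $\psi=q$.
- If $\ell=n$, put $w_s=\bar w=(w_-+w_+)/2$, $\sqrt X=w_s-w$ and $\psi=q/\sqrt X$.

Let $\varepsilon$ be the value of $X$ at $w_-$. The discriminant of $E$ has a simple zero at $\alpha_+$, so $\alpha$ is holomorphic in $\varepsilon$ near $0$.

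In the first case $E=mX(X-\varepsilon)$, and $\bar q$ has a positive limit $\psi_0$ as $X,\varepsilon\to0$. In the second, $E=m(X-\varepsilon)$ and $\bar q=\psi_0\sqrt X$, with $\psi_0=2n/(n+1)$. Equation (2.3) becomes
$$X(X-\varepsilon)\frac{d\psi}{dX}=H,$$
with $H=-p(N+q)\Phi/m$ in the first case and $H=-p(N+q)\Phi/(2m)-(X-\varepsilon)\psi/2$ in the second. The function $H$ is holomorphic in $(\sqrt X,\varepsilon,\psi)$ near $(0,0,\psi_0)$. At that point $H=0$ and $h:=H_\psi>0$.

Substitute $X=\varepsilon/(1-e^{\varepsilon\tau})$, so that $d\psi/d\tau=H$. We solve
$$\Psi(\tau)=\psi_0-\int_\tau^{+\infty}e^{h(\tau-\tau')}\big[H-h(\Psi-\psi_0)\big](\tau')\,d\tau' \tag{2.5}$$
along rightward paths with slope in $[-1,1]$. When $X$ and $\varepsilon$ are uniformly small, this is a contraction on a small sup-norm ball about $\psi_0$. Fix $T$ large, and then $T_1\gg T$. We use (2.5) on two domains.

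*Real $\varepsilon$.* Use the strip $0\le\operatorname{Im}\tau\le\pi/\varepsilon$ with the triangle $|\operatorname{Re}\tau|+\operatorname{Im}\tau<T$ removed. Every point is joined to $+\infty$ by an admissible path, and $|X|\lesssim\max(\varepsilon,1/T)$. We obtain a solution that is continuous on this domain and holomorphic inside it. Let $q_\Psi$ be the corresponding solution of (2.3).

The end $\operatorname{Re}\tau\to-\infty$ corresponds to an upper half-neighborhood of $s=0$. The contraction estimate gives $q_\Psi\to q_*$ there.

On the upper edge, $\Psi$ is real and $0<X<\varepsilon$. This edge gives an orbit $\Sigma\subset\{z<0\}$ of (2.2), running from an equilibrium $P_s$ with $w=w_s$ to $P$. On the ray $\tau\le-T$, we have $w<w_-$ and $\Psi$ may be nonreal.

*Complex $\varepsilon$ with $\operatorname{Re}(1/\varepsilon)>T_1$.* Use the polygonal path $-T\to iT\to T\to+\infty$. If $|\varepsilon\tau|\le1/2$, then $|X|\lesssim1/T$. Otherwise $\tau$ is real, and
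$$|e^{\varepsilon\tau}-1|\ge\tau\operatorname{Re}\varepsilon\ge\tau T_1|\varepsilon|^2\ge T_1|\varepsilon|/2,$$
so $|X|\le2/T_1$. The solution is therefore bounded and holomorphic in $\varepsilon$. For real $\varepsilon$ it agrees with the previous one.

By Step 1, the value of $\psi$ on $\Gamma$ at $X(-T)$ is holomorphic near $\varepsilon=0$. Consequently
$$J(\varepsilon)=\Psi(-T)-\psi_\Gamma(X(-T))$$
is a bounded holomorphic function of $1/\varepsilon$ on a half-plane.

If $J(\varepsilon)=0$ for a real $\varepsilon$, then $q_\Gamma=q_\Psi$ is real on both sides of $s=0$. By Schwarz reflection, $\alpha$ is then regular. Step 4 therefore shows that $J\not\equiv0$.

### Step 6. Choosing $\alpha$

For real $\varepsilon$, both $\operatorname{Re}J$ and $\operatorname{Im}J$ are restrictions of bounded holomorphic functions on the half-plane. Let $J_1=\operatorname{Im}J$ unless this vanishes identically, and let $J_1=J$ otherwise.

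By the Blaschke condition, the small real zeros $\varepsilon_i$ of $J_1$ satisfy $\sum\varepsilon_i<\infty$. Since $\beta\sim h/\varepsilon$, we get $\sum1/\beta(\varepsilon_i)<\infty$. So infinitely many of the intervals $[5j,5j+4]$ contain no $\beta(\varepsilon_i)$. There are therefore intervals $I$ of arbitrarily small $\varepsilon$ on which $J_1\ne0$ and $\beta$ varies by $4$.

By (2.4), $q_\Psi-q_\Gamma\sim A(\varepsilon)s^\beta$. Applying (2.4) also to $q_\Psi$ and its conjugate shows that $\operatorname{Im}A=0$ exactly when $\operatorname{Im}J=0$. On $I$, the continuous function $A$ is thus either never real, or real and never zero. In both cases its argument varies by at most $\pi$. Since $\pi\beta$ varies by $4\pi$, there is $\varepsilon\in I$ with
$$A(\varepsilon)e^{i\pi\beta(\varepsilon)}>0.$$

Fix this $\varepsilon$ and continue $q_\Gamma$ through the upper half-plane to $s<0$. There,
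$$q_\Gamma=q_\Sigma-|A||s|^\beta(1+o(1)).$$
Its imaginary part is $o(|s|^\beta)$, so it vanishes by (2.4). By reflection, $\alpha$ is regular. Since $w'=q_\Gamma(w)>0$, the profile is analytic across $R=1$. For small $s<0$ we have $q_\Gamma<q_\Sigma$ and $K<0$, so the continued orbit lies below $\Sigma$ in the $(w,z)$ plane.

### Step 7. The exterior

In $z<0$, increasing $R$ corresponds to backward time for (2.2). The continued orbit lies in the region $\mathcal O\subset\{w<w_s,\ z>-1\}$ bounded above by $\Sigma$ and by $\{z=0,\ w\le w_-\}$. This region is backward invariant: $\dot z>0$ on $\{z=0,\ w<w_-\}$, and $\dot w>0$ on $\{w=w_s\}$ below $P_s$.

The backward orbit is bounded. For very negative $w$ we have $\dot z\gtrsim(1+z)w^2$ and $|\dot w|\lesssim|w|^3$, and $\dot w<0$ if $1+z\le1/(2n)$. So $|w|$ can grow backward only while $|d\log|w|/dz|\lesssim1$, and $z$ is monotone during any such excursion.

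The equilibria in $\overline{\mathcal O}$ are the sink $P$, the source $(0,-1)$, and $P_s$. The last is a saddle. For $\ell>n$ this follows from the determinant formula above. For $\ell=n$, its Jacobian in the coordinates $(w,q)$ has a zero diagonal entry and two negative off-diagonal entries.

The simply connected region $\mathcal O$ contains no equilibrium, hence no periodic orbit. The backward limit set cannot contain $P$. If it contained $P_s$, it would contain $\Sigma$, the only unstable branch in $\overline{\mathcal O}$, and hence $P$. By the Poincaré–Bendixson theorem, the orbit tends to $(0,-1)$ as $R\to\infty$.

Near this point, $V=(w,\sqrt{1+z})$ solves an analytic system $V'=-rV+O(|V|^2)$ that leaves $\{V_2=0\}$ invariant. This gives (a). Property (b) follows from $z<0$ and $p>0$. ∎

## 3. Collision estimates

Let $\mu=(2\pi)^{-\ell/2}e^{-|\xi|^2/2}$. For functions of $\xi\in\mathbb R^\ell$, put
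$$\langle F,G\rangle=\int FG\mu^{-1}d\xi,\qquad (f,g)_q=\int fg\langle\xi\rangle^{2q}d\xi.$$
Write $|F|$ and $|f|_q$ for the corresponding norms, and $|F|_*=|\langle\xi\rangle^{\gamma/2}F|$.

An orthonormal basis of the collision invariants in $L^2(\mu)$, indexed by $0,\dots,n+1$, is
$$\psi=\Big(\frac{|\xi|^2}{\sqrt{\ell(\ell+2)}},\ \xi_1,\dots,\xi_n,\ \frac{|\xi|^2-\ell-2}{\sqrt{2(\ell+2)}}\Big).$$
Put $\mathbf e=\mu\psi$. A function $g$ is *microscopic* if $\langle g,\mathbf e\rangle=0$. Every $Q(F,G)$ is microscopic, and $Q(\mu,\mathbf e)=0$.

**Lemma 3.** *There are $c_0>0$ and $q_*>\ell$ such that, for microscopic $g$ and arbitrary $F,G,H$,*
$$\langle Q(\mu,g),g\rangle\le-c_0|g|_*^2, \tag{3.1}$$
$$|\langle Q(F,G),H\rangle|\lesssim\min\big\{|F|_*|G|_*|H|_*,\ |F|\,|G|\,|\langle\xi\rangle H|\big\}. \tag{3.2}$$
*For each $q\ge q_*$ there is a radial function $0\le\mathcal A\in C_c^\infty$ such that*
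$$|Q(f,h)|_{q-\gamma/2}\lesssim_q|f|_{q+\gamma/2}|h|_\ell+|f|_\ell|h|_{q+\gamma/2}, \tag{3.3}$$
$$(2Q(\mu,h)-\mathcal Ah,h)_q\le-c_0|h|^2_{q+\gamma/2}. \tag{3.4}$$

*Proof.* For (M), (3.1) is Mouhot's theorem [14, Theorem 1.1]. It holds in every dimension provided
$$\inf_{\sigma_1,\sigma_2}\int\min\{b(\sigma_1\cdot\sigma),b(\sigma_2\cdot\sigma)\}\,d\sigma>0.$$
For our $b$, this integral is a positive continuous function on a compact set.

For (P), write $g=\mu\phi$. The Dirichlet form is a fixed multiple of the $B$-weighted conditional variance of $\phi(v)+\phi(v_*)$ under $\mu\otimes\mu$, given $(\bar v+\bar v_*,|W|)$. Conditioning on the finer data $(v+v_*,|v-v_*|)$ decreases this variance, and $|W|\ge|v-v_*|/\sqrt2$. So the form dominates a multiple of the form for (M) in dimension $\ell$ with constant $b$. Since $g$ is even in $\hat v$, it is microscopic for that model too. This proves (3.1).

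Both bounds in (3.2) follow from Cauchy–Schwarz, because collisions preserve $B$ and the measure $\mu\otimes\mu$. For the first, split $B$ equally between the two factors. For the second, put all of $B$ with $H$.

We may take $b$ even, since this does not change $Q$. Then $v'$ and $v_*'$ have the same law in both models. With $q'=q-\gamma/2$ and $\|H\|_{L^2}=1$, we claim that
$$\iint B|f(v)h(v_*)|\,\mathbb E\big[\langle v'\rangle^{q'}|H(v')|\big]\le\epsilon_q|f|_{q+\gamma/2}|h|_\ell+C_q|f|_\ell|h|_{q+\gamma/2}, \tag{3.5}$$
where $\epsilon_q\to0$ as $q\to\infty$. We use $\|\langle v\rangle^\gamma h\|_{L^1}\lesssim|h|_\ell$ throughout.

*Model (M).* Put $\mathsf c=\cos(\vartheta/2)$ and $\mathsf s=\sin(\vartheta/2)$. Expanding $|v'|^2$ gives $\langle v'\rangle\le\mathsf c\langle v\rangle+\mathsf s\langle v_*\rangle$. Hence
$$\langle v'\rangle^{q'}\le2\mathsf c^{q'}\langle v\rangle^{q'}+C_q\mathsf s^{q'}\langle v_*\rangle^{q'}.$$
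Since $|v'-v_*|=\mathsf c|v-v_*|$, rotation invariance gives $\int\mathbb E[H(v')^2\mid\vartheta]\,dv=\mathsf c^{-d}$. The corresponding integral in $v_*$ equals $\mathsf s^{-d}$. Now $B\le\langle v\rangle^\gamma\langle v_*\rangle^\gamma$ and Cauchy–Schwarz give (3.5), with $\epsilon_q\lesssim\mathbb E\,\mathsf c^{q'-d/2}\to0$.

*Model (P).* The projection to $\mathbb R^{3+\delta}$ of the uniform measure on $\mathbb S^{2+2\delta}$ has density proportional to $(1-|y|^2)_+^{\delta/2-1}$, which is bounded. So the density of $v'$ is at most
$$C|W|^{-\ell}\lesssim(|v-o|+|v'-o|)^{-\ell},\qquad o=(\bar v_*,0),$$
on its support. The last kernel is bounded on $L^2$, by Schur's test with $|v-o|^{-\ell/2}$. The same holds with $v$ and $v_*$ exchanged.

Where $\langle v_*\rangle\ge\langle v\rangle/q$, we have $B\langle v'\rangle^{q'}\le C_q\langle v_*\rangle^{q+\gamma/2}$. This gives the second term of (3.5). Elsewhere $|W|\asymp\langle v\rangle$, and the kernel pairing $\langle v\rangle^{q+\gamma/2}f$ with $H$ is at most
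$$C\langle v\rangle^{-\ell}\big(\langle v'\rangle/\langle v\rangle\big)^{q'}\mathbf 1_{\langle v'\rangle\le(1+1/q)\langle v\rangle}.$$
Its integrals in $v$ and in $v'$ are $O(1/q)$. Schur's test gives the first term.

The loss terms satisfy (3.3) directly, so (3.3) follows. Finally, $\int B\mu(v_*)\,dv_*\gtrsim\langle v\rangle^\gamma$. Applying (3.5) to the pair $(h,\mu)$ gives, for large $q$,
$$2(Q(\mu,h),h)_q\le-2c_0|h|^2_{q+\gamma/2}+C_q|h|_\ell^2.$$
The last term is absorbed outside a large ball. This proves (3.4). ∎

## 4. The background and the linearized Euler equations

By (1.2) and Theorem 2, fix a profile with
$$r=1+\alpha\in(1,2),\qquad \omega:=(\ell+\gamma)\alpha-r>0.$$
We work on $[t_0,0)$. Constants do not depend on $t_0$, and $o(1)$ refers to $t_0\uparrow0$.

Put $L=(r|t|)^{1/r}$, $L_0=L(t_0)$ and $y=x/L$. Let $0\le\chi\le1$ be smooth, equal to $1$ for $|x|\le1$ and to $0$ for $|x|\ge2$. Define
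$$u=\chi L^{-\alpha}U(y),\qquad c=\chi L^{-\alpha}\mathcal C(y)+1-\chi,\qquad \theta=\frac{\ell c^2}{\ell+2},$$
$$\xi=\frac{v-u}{\sqrt\theta},\qquad M=\mu(\xi),\qquad \nu=\theta^{(\ell+\gamma)/2}.$$
In case (P), the last $\delta$ components of $u$ are zero.

On $|x|\le1$, the fields $(\theta^{\ell/2},u,\theta)$ solve the Euler equations. Thus $DM$ is microscopic there.

Velocity norms are always taken in the variable $\xi$, in which $Q$ acquires the factor $\nu$. The derivatives $\partial_t$ and $\nabla=\nabla_x$ are always taken at fixed $v$. In particular, derivatives of microscopic functions are microscopic.

Write $\phi\in\mathcal S^a$ if $|\partial_t^i\nabla^j\phi|\lesssim_j(L+|x|)^{a-ri-j}$ for $i\le1$ and all $j$. By (a) and the Euler equations, $u,c\in\mathcal S^{-\alpha}$ and $c\asymp(L+|x|)^{-\alpha}$. Put
$$\mathcal H\phi=\partial_t\phi+u\cdot\nabla\phi+c|\nabla\phi|,\qquad \mathfrak G=\max_{|e|=1}(-e\cdot\nabla u\,e)+|\nabla c|.$$

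**Lemma 4.** *There are $\eta>0$ and $\lambda\in\mathcal S^1$ such that $\lambda\asymp L+|x|$ and, for small $|t|$,*
$$\lambda^{-1}\mathcal H\lambda+\mathfrak G\le-\eta\lambda^{-r}. \tag{4.1}$$

*Proof.* We need $\mathcal HT+r\mathfrak GT\le-r\eta$ for $T=\lambda^r$. The left side is subadditive in $T$.

Take $T_1=L^r\Lambda(|y|)$, where $\Lambda$ is smooth, positive, nonincreasing, and constant near $[0,1]$ and near infinity. For $|x|\le1$,
$$\mathcal HT_1+r\mathfrak GT_1=r(\mathfrak g-1)\Lambda+\big((y+U)\cdot y/|y|-\mathcal C\big)\Lambda'.$$
By (a) and (c), $\mathfrak g-1$ is uniformly negative outside a compact annulus in $\{|y|>1\}$. On that annulus take $\Lambda'/\Lambda$ very negative and use (b). The expression is then uniformly negative. For $|x|>1$ it equals $-r\Lambda(\infty)+O(L^r)$.

Now add a small multiple of $T_2=(L^2+\sum_i(2-2\cos x_i))^{r/2}\in\mathcal S^r$, for which $\mathcal HT_2+r\mathfrak GT_2\lesssim1$. ∎

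We have $\nu\asymp\lambda^{-r-\omega}$, whereas transport acts at rate $\lambda^{-r}$. Each $x$-derivative of $M$ or $\mathbf e$ costs $\lambda^{-1}$ times a polynomial in $\xi$. The operator $D$ costs $\lambda^{-r}$ times such a polynomial.

For functions of $x$, or of $(x,v)$, define
$$[F]_j=\sum_{i\le j}\lambda^i|\nabla^iF|,\qquad \|F\|_{s,j}^2=\int\lambda^{-2s-n}[F]_j^2\,dx.$$

For $a(t,x)\in\mathbb R^{n+2}$, the linearized Euler operator is
$$\mathcal Ea:=\langle D(a\cdot\mathbf e),\mathbf e\rangle=\partial_ta+(u_i+cJ_i)\partial_ia+\mathcal Ba.$$
Here $J_i=e_0\otimes e_i+e_i\otimes e_0$, and $|\nabla^j\mathcal B|\lesssim\lambda^{-r-j}$.

Fix $s\in[0,\omega]$. Put $a_j=\nabla^ja$, $W_j=\lambda^{2j-2s-n}$ and $\mathsf A_j=\int W_j\lambda^{-r}|a_j|^2$. We claim that
$$\frac d{dt}\int W_j|a_j|^2\le(C_0-\eta j)\mathsf A_j+C_j\sum_{i<j}\mathsf A_i+2\int W_j\,a_j\cdot\nabla^j\mathcal Ea, \tag{4.2}$$
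with $C_0$ independent of $j$ and $s$.

Differentiating the weight contributes at most $2j\int W_j\lambda^{-1}(\mathcal H\lambda)|a_j|^2+C\mathsf A_j$. The leading commutator is the sum, over the components $b$ of $\nabla^{j-1}a$, of
$$-2j\int W_j\Big[\partial_lu_i\,\partial_lb\cdot\partial_ib+\partial_lc\,\big(\partial_lb^0\,\partial_ib^i+\partial_lb^i\,\partial_ib^0\big)\Big].$$
Two integrations by parts replace $\partial_lb^0\partial_ib^i$ by $\partial_ib^0\partial_lb^i$, up to lower-order terms. The sum is then at most $2j\int W_j\mathfrak G|a_j|^2$. All other terms are bounded by $C\mathsf A_j+C_j\sum_{i<j}\mathsf A_i$. So (4.1) gives (4.2).

Fix $k\ge2n+4$ with $\eta(k-1)\ge C_0+1$, and put $s_1=\omega/4$.

**Lemma 5.** *There are $s_2\in(5\omega/8,3\omega/4)$ and a finite-dimensional space $V\subset C_c^\infty(\mathbb R^n;\mathbb R^{n+2})$, independent of $t_0$, with the following property. Put*
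$$\|a\|_Y^2=\sup_t\|a\|^2_{s_2,k-1}+\int\|a\|^2_{s_2+r/2,k-1}\,dt.$$
*Given $a^{\rm in}$ and $S$ for which the right side below is finite, there is a unique $\mathbf p\in V$ such that the solution of $\mathcal Ea=S$, $a(t_0)=a^{\rm in}+\mathbf p(x/L_0)$, lies in $Y$. It depends linearly on the data, and*
$$\|a\|_Y^2+L_0^{-2s_2}|\mathbf p|^2\lesssim\|a^{\rm in}\|^2_{s_2,k-1}+\int\|S\|^2_{s_2-r/2,k-1}\,dt. \tag{4.3}$$

*Proof.* The bounded function $\zeta=|t|\lambda^{-r}$ satisfies $\mathcal H\zeta\le-(1-C\zeta)\lambda^{-r}$. Choose $R>1$ so that $C\zeta\le1/2$ for $|y|\ge R$.

In the variables $\tau=\log(L_0/L)$ and $y$, the operator $L^r\mathcal E$ is autonomous and symmetric hyperbolic on the ball $B_R$. By (b), no characteristic enters the ball. It therefore generates a strongly continuous semigroup $\mathbb S(\tau)$ on $H^{k-1}(B_R)$.

Extend the data to $B_{2R}$ and apply (4.2) with $s=\omega$ and $j=k-1$. Using the ordinary energy estimate for lower derivatives, we get
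$$\|\mathbb S(\tau)a\|_{H^{k-1}}\le Ce^{-\omega\tau}\|a\|_{H^{k-1}}+C(\tau)\|a\|_{H^{k-2}}.$$
The embedding $H^{k-1}(B_R)\subset H^{k-2}(B_R)$ is compact. By Hennion's theorem [9], this inequality bounds the essential spectral radius of $\mathbb S(1)$ by $e^{-\omega}$.

Choose $s_2$ in the stated interval so that the spectrum avoids the circle of radius $e^{-s_2}$. Let $\Pi$ be the finite-rank spectral projection for the exterior of that circle. For some $\epsilon>0$ and all $\tau\ge0$,
$$\|\mathbb S(\tau)(1-\Pi)\|\lesssim e^{-(s_2+\epsilon)\tau},\qquad \|\mathbb S(-\tau)\Pi\|\lesssim e^{(s_2-\epsilon)\tau}.$$

By density, choose $V\subset C_c^\infty(B_{2R})$ that $\Pi$ maps isomorphically onto its range. For $a\in Y$ it is necessary that
$$\Pi(a^{\rm in}+\mathbf p)=-\int_0^\infty\mathbb S(-\tau)\Pi(L^rS)\,d\tau,$$
and this determines $\mathbf p$. With this choice, Duhamel's formula and Young's inequality bound
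$$L_0^{-2s_2}|\mathbf p|^2+\int L^{-2s_2}\|a\|^2_{H^{k-1}(B_R)}\,d\tau \tag{4.4}$$
by a constant times the right side of (4.3).

Finally, perform the ordinary energy estimate for $j\le k-1$ with the weights $e^{K\zeta}\lambda^{2j-2s_2-n}$. The commutators cost $C\lambda^{-r}$, with $C$ independent of $K$. On $|y|\ge R$, the new factor supplies the damping $-K\lambda^{-r}/2$. For a large fixed $K$, the only remaining error lies in $|y|\le R$, and its time integral is controlled by (4.4). This proves (4.3). ∎

## 5. Linear kinetic estimates

Choose $s_3\ge s_2+r/2+\omega$ so large that the decreasing exponents
$$q_j=\frac{s_3+n/2-j}{\alpha}-\frac\ell2,\qquad 0\le j\le k,$$
satisfy $q_k\ge q_*+q_\circ+4$. Then $\theta^{q_j+\ell/2}\asymp\lambda^{2j-2s_3-n}$. Fix one function $\mathcal A(\xi)$ for which (3.4) holds with $q=q_0,\dots,q_k$ and $q=q_k-1$. Put
$$\mathcal L=2Q(M,\cdot),\qquad \kappa=\lambda^{s_3}\langle\xi\rangle^N,\qquad \varpi=\nu\langle\xi\rangle^\gamma+\kappa.$$
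We have $\varpi\ge\nu^{1-4n/N}\kappa^{4n/N}$. So for a sufficiently large fixed $N$,
$$\varpi\gtrsim\nu\lambda^{\omega/4}\langle\xi\rangle^{4n},\qquad\text{and hence}\qquad \lambda^{-r}\langle\xi\rangle^3\le\epsilon\varpi+C_\epsilon\quad\text{for every }\epsilon>0. \tag{5.1}$$
Also $|\nabla^j\kappa|\lesssim\lambda^{-j}\kappa$.

We will construct $f=M+F+h$, where
$$DF-\mathcal LF+\kappa F=-DM+Q(F,F)+\nu\mathcal Ah, \tag{5.2}$$
$$Dh-\mathcal Lh+\nu\mathcal Ah=\kappa F+Q(2F+h,h). \tag{5.3}$$
The sum of these equations is (1.1).

### 5.1. The Gaussian part

Write $F=a\cdot\mathbf e+g$, with $g$ microscopic. Then $[F]_j\asymp[a]_j+[g]_j$. Let $\|\cdot\|_{s,k,\pm}$ be the norm $\|\cdot\|_{s,k}$ with each $|\nabla^jF|$ replaced by $|\varpi^{\pm1/2}\nabla^jF|$. Put
$$\|F\|_X^2=\sup_t\|F\|^2_{s_1,k}+\int\|g\|^2_{s_1,k,+}\,dt,\qquad \|F\|_{\mathcal X}=\|F\|_X+\|a\|_Y.$$

**Proposition 6.** *Let $|t_0|$ be small and let $S_1$ be microscopic. Suppose*
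$$\mathcal N^2:=\|\varphi\|^2_{s_2,k}+\int\Big(\|S_1\|^2_{s_1,k,-}+\|S_2\|^2_{s_2-r/2,k}\Big)dt<\infty.$$
*There is a unique $\mathbf p\in V$ for which the solution of*
$$DF-\mathcal LF+\kappa F=S_1+S_2,\qquad F(t_0)=\varphi+\mathbf p(x/L_0)\cdot\mathbf e,$$
*lies in $\mathcal X$. The pair $(F,\mathbf p)$ is linear in the data, and $\|F\|_{\mathcal X}+L_0^{-s_2}|\mathbf p|\lesssim\mathcal N$.*

*Proof.* **Existence on $[t_0,t_1]$, $t_1<0$.** Restrict the equation to $|v|\le K$, replacing $\mathcal L$ by $\mathbf 1_{|v|\le K}\mathcal L\mathbf 1_{|v|\le K}$. This is a bounded perturbation of free transport.

By (3.1), $\langle\mathcal LF,F\rangle\le-c_0\nu|F|_*^2+C\nu|F|^2$. Use this, (3.2) and (5.1) successively for $j=0,\dots,k$. They bound $\nabla^jF$ in $L^\infty_tL^2_x$ and $\varpi^{1/2}\nabla^jF$ in $L^2_{t,x}$, with constants depending on $t_1$ but not on $K$. A weak limit solves the problem, and the same estimate gives uniqueness.

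We may compute below as if $F$ were smooth. Indeed, cutting off in $v$ and then mollifying in $(t,x)$ commutes with $D$, and the errors tend to zero in the source norms on compact time intervals.

**Energy estimate.** Put $g_j=\nabla^jg$ and $\mathcal R_j=\lambda^{-j}([S_2]_j+[F]_j)$. Taking moments gives
$$\mathcal Ea=\langle S_2-\kappa F-v_i\partial_ig,\mathbf e\rangle. \tag{5.4}$$
Since $|v|\lesssim\lambda^{1-r}\langle\xi\rangle$, it follows that
$$\nabla^j\mathcal Ea=-\langle v_i\partial_ig_j,\mathbf e\rangle+O\big(\lambda^{-r-j}[g]_j+\mathcal R_j\big). \tag{5.5}$$

Next apply $\nabla^j$ to the kinetic equation and pair it with $g_j$. The term $\partial_ta_j\cdot\mathbf e$ is orthogonal to $g_j$. We express $\partial_ta_i$ for $i<j$ by means of (5.5). This gives
$$\langle\nabla^jD(a\cdot\mathbf e),g_j\rangle=\partial_ia_j\cdot\langle v_ig_j,\mathbf e\rangle+O\big(\lambda^{-r-j}[F]_j+\mathcal R_j\big)|g_j|. \tag{5.6}$$

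Take $s=s_1$ in $W_j$, and put
$$\mathsf E_j=\int W_j(|a_j|^2+|g_j|^2),\qquad \mathsf G_j=\int W_j|\varpi^{1/2}g_j|^2.$$
Add (4.2) to the energy identity for $g_j$. The terms are estimated as follows.

- The terms with $j+1$ derivatives in (5.5) and (5.6) combine into $\partial_i(a_j\cdot\langle v_ig_j,\mathbf e\rangle)+O(\lambda^{-r}|a_j||g_j|)$. After integration by parts they contribute $O(\int W_j\lambda^{-r}|a_j||g_j|)$.
- Applying $D$ to the weight $W_j\theta^{-\ell/2}M^{-1}$ costs $O(\lambda^{-r}\langle\xi\rangle^3)$. By (5.1), this contributes at most $\epsilon\mathsf G_j+C_\epsilon\mathsf E_j$.
- By (3.1), the first bound in (3.2), and $|\nabla^i\kappa|\lesssim\lambda^{-i}\kappa$, the term $\nabla^j(\mathcal Lg-\kappa g)$ contributes at most $-2c'\mathsf G_j+C\sum_{i<j}\mathsf G_i$, for some $c'>0$.
- The term $\kappa\,a\cdot\mathbf e$ contributes at most $C\sum_{i\le j}\mathsf E_i$.

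In each mixed term, use Young's inequality with a small constant in front of $\lambda^{-r}|a_j|^2$. Absorb the resulting multiples of $\lambda^{-r}|g_i|^2$ by (5.1). We obtain
$$\mathsf E_j'+c'\mathsf G_j\le(C_0+1-\eta j)\mathsf A_j+C\sum_{i<j}(\mathsf A_i+\mathsf G_i)+C\sum_{i\le j}\mathsf E_i+C\|S_1\|^2_{s_1,k,-}+C\|S_2\|^2_{s_1-r/2,k}.$$
The coefficient of $\mathsf A_k$ is nonpositive. Sum over $j\le k$ with rapidly decreasing positive coefficients to absorb the lower $\mathsf G_i$. Gronwall's inequality gives
$$\|F\|_X^2\lesssim\mathcal N^2+L_0^{-2s_1}|\mathbf p|^2+\int\|a\|^2_{s_1+r/2,k-1}\,dt.$$
Since $s_2>s_1$ and $\lambda^r\gtrsim|t|$, we have $\int_{t_0}^0\sup_x\lambda^{2(s_2-s_1)-r}dt=o(1)$. Therefore, uniformly in $t_1$,
$$\|F\|_X\le C\mathcal N+o(1)\big(\|a\|_Y+L_0^{-s_2}|\mathbf p|\big). \tag{5.7}$$

**Choice of $\mathbf p$.** Because $s_2<s_1+\omega/2$, we have $\lambda^{-2s_2-r}\lesssim\lambda^{-2s_1}\nu$. So (5.4) gives
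$$\int\|\mathcal Ea\|^2_{s_2-r/2,k-1}\,dt\lesssim\|F\|_X^2+\mathcal N^2. \tag{5.8}$$

Require $\mathbf p$ to be the element selected by Lemma 5 for the datum $\langle\varphi,\mathbf e\rangle$ and the source $\mathbf 1_{t<t_1}\mathcal Ea$. This is a square affine system on the finite-dimensional space $V$. For any solution of it, (4.3), (5.7) and (5.8) give the asserted bound on $[t_0,t_1]$. In particular, the homogeneous system has only the zero solution, so the system is solvable.

Let $t_1\uparrow0$ along a sequence for which $\mathbf p$ converges. This gives a solution in $\mathcal X$ with the asserted bound. Conversely, any solution in $\mathcal X$ satisfies (4.3), by (5.8) and the uniqueness in Lemma 5. It therefore obeys the same bound, which gives uniqueness and linearity. ∎

**Lemma 7.** $\displaystyle\int\|Q(F,G)\|^2_{s_1,k,-}\,dt\lesssim\|F\|_{\mathcal X}^2\|G\|_{\mathcal X}^2.$

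*Proof.* The second bound in (3.2), together with (5.1), gives
$$|\varpi^{-1/2}\nabla^jQ(F,G)|\lesssim\nu^{1/2}\lambda^{-\omega/8}\sum_{i\le j}|\nabla^iF||\nabla^{j-i}G|.$$
Estimate the factor with more derivatives by $\sup_t\|\cdot\|_{s_1,k}$. It remains to show that
$$\int\sup_x\nu\lambda^{-\omega/4}[F]^2_{\lfloor k/2\rfloor}\,dt\lesssim\|F\|^2_{\mathcal X}.$$

We use $H^n\subset L^\infty$ on balls of radius comparable to $\lambda$. For $a$, the bound follows from $\nu\lambda^{-\omega/4}\lesssim\lambda^{-r-2s_2}$.

For $g$, apply the embedding to the $L^2(dv)$-valued functions $\theta^{-\ell/4}M^{-1/2}\nabla^ig$. Differentiating the Gaussian $n$ times costs at most $\langle\xi\rangle^{2n}$. By (5.1), $\nu\lambda^{-\omega/4}\langle\xi\rangle^{4n}\lesssim\lambda^{-2s_1}\varpi$. So this part is bounded by $\int\|g\|^2_{s_1,k,+}dt$. ∎

### 5.2. The polynomial tail

Put $\Theta_j=\theta^{q_j+\ell/2}$ and
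$$\mathsf T_j=\int\Theta_j|\nabla^jh|^2_{q_j}\,dx,\qquad \mathsf D_j=\int\Theta_j\nu|\nabla^jh|^2_{q_j+\gamma/2}\,dx,$$
$$\|h\|_Z^2=\sum_{j\le k}\Big(\sup_t\mathsf T_j+\int\mathsf D_j\,dt\Big),\qquad \|S\|_{Z'}^2=\sum_{j\le k}\iint\Theta_j\nu^{-1}|\nabla^jS|^2_{q_j-\gamma/2}\,dx\,dt.$$

**Lemma 8.** *The problem $Dh-\mathcal Lh+\nu\mathcal Ah=S$, $h(t_0)=0$, has a unique solution with $\|h\|_Z\lesssim\|S\|_{Z'}$. Moreover,*
$$\|Q(F+\tilde h,h)\|_{Z'}\lesssim(\|F\|_X+\|\tilde h\|_Z)\|h\|_Z. \tag{5.9}$$

*Proof.* In the original variables,
$$\mathsf T_j=\iint(\theta+|v-u|^2)^{q_j}|\nabla^jh|^2\,dx\,dv.$$
We have $|D\theta|\lesssim\lambda^{-r}\theta\langle\xi\rangle$ and $|Du|\lesssim\lambda^{-r}\sqrt\theta\langle\xi\rangle$. Hence, uniformly in $v$,
$$|D\log(\theta+|v-u|^2)|\lesssim\lambda^{-r}\le\epsilon\nu+C_\epsilon.$$

Use (3.4) for the principal term. For the commutators, use (3.3) and the fact that $q_j\le q_i$ when $i\le j$. This gives
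$$\mathsf T_j'+c'\mathsf D_j\le C\sum_{i<j}\mathsf D_i+C\mathsf T_j+C\int\Theta_j\nu^{-1}|\nabla^jS|^2_{q_j-\gamma/2}\,dx.$$
Induction on $j$ proves the bound. Existence follows by velocity truncation, as before.

By (3.3), each term in (5.9) is bounded, after possibly exchanging $h$ and $\tilde h$, by the $L^2_{t,x}$ norm of
$$\nu^{1/2}\lambda^{j-s_3-n/2}\,|\nabla^ih|_{q_j+\gamma/2}\,|\nabla^{j-i}G|_{q'},$$
where $(G,q')=(\tilde h,\ell)$ or $(F,q_0+1)$. Polynomial velocity weights are uniformly comparable on balls of radius comparable to $\lambda$. So Sobolev's inequality applies without loss of weight.

If $j-i\le k-n$, put the factor $G$ in $L^\infty_{t,x}$. Otherwise $i+n\le j$. Then put the factor $h$ in $L^2_tL^\infty_x$, which is allowed because $q_{i+n}\ge q_j$. ∎

## 6. Proof of Theorem 1

### Construction

We solve (5.2)–(5.3) with
$$h(t_0)=0,\qquad F(t_0)=M\big(e^{\mathbf p(x/L_0)\cdot\psi(\xi)}-1\big)=:\mathbf p(x/L_0)\cdot\mathbf e+\varphi(\mathbf p).$$
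For small $\mathbf p$, the datum $f(t_0)=Me^{\mathbf p\cdot\psi}$ is a smooth positive local Maxwellian. Also $\|\varphi(\mathbf p)\|_{s_2,k}\lesssim L_0^{-s_2}|\mathbf p|^2$, with the corresponding bound for differences.

Give triples $(F,h,\mathbf p)$ the norm $\|F\|_{\mathcal X}+\|h\|_Z+L_0^{-s_2}|\mathbf p|$. Put $\chi_1(x)=\chi(2x)$. Map a triple to a new one by applying Proposition 6 with
$$\varphi=\varphi(\mathbf p),\qquad S_1=-\chi_1DM+Q(F,F),\qquad S_2=-(1-\chi_1)DM+\nu\mathcal Ah,$$
and Lemma 8 with $S=\kappa F+Q(2F+h,h)$.

The constant terms are $o(1)$. Indeed, $(1-\chi_1)DM$ is bounded in the relevant norm, and
$$\int_{t_0}^0\|\chi_1DM\|^2_{s_1,k,-}\,dt\lesssim\int_{t_0}^0\!\!\int\lambda^{\omega/2-r-n}\,dx\,dt=o(1).$$

The linear terms have norm $o(1)$. By the choice of $s_3$,
$$\int\|\nu\mathcal Ah\|^2_{s_2-r/2,k}\,dt\lesssim|t_0|\,\|h\|_Z^2,\qquad \|\kappa F\|^2_{Z'}\lesssim|t_0|\,\|F\|_X^2.$$
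The first bound uses the compact support of $\mathcal A$. The second uses the fact that the Gaussian norm controls every polynomial norm.

The remaining terms obey quadratic bounds with uniform constants, by Lemmas 7 and 8. For small $|t_0|$, the map is therefore a contraction on a ball of radius $o(1)$. Its fixed point gives a solution $f=M+F+h$ of (1.1) on $[t_0,0)$.

### Blow-up

Sobolev's inequality with polynomial weights gives
$$\big|f(t,x,u+\sqrt\theta\,\cdot\,)-\mu\big|_{q_k}\le o(1)\,\lambda(t,x)^{\omega/4}. \tag{6.1}$$
At $x=0$ we have $u=0$ and $\lambda\asymp|t|^{1/r}$, and $\theta$ is a constant multiple of $|t|^{-2\alpha/r}$. Hence the density at $x=0$ is asymptotic to $\theta^{\ell/2}$, and the second moment to $\ell\theta^{1+\ell/2}$. This proves assertion 3.

### Positivity and uniqueness

Fix $t_1<0$. By (6.1), $f\in L^\infty_{t,x}L^1(\langle v\rangle^3dv)$ on $[t_0,t_1]$. We use the classical weighted $L^1$ argument [2, 6].

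Test the equation with $-\langle v\rangle^2\mathbf 1_{f<0}$, and expand
$$Q(f,f)=Q(f_+,f_+)-2Q(f_-,f_+)+Q(f_-,f_-).$$
The first term gives a nonpositive contribution. By conservation of energy, the other two contribute at most $C\iint Bf_-(v)|f(v_*)|\langle v_*\rangle^2$ at each $x$. Thus
$$\frac d{dt}\iint f_-\langle v\rangle^2\le C(t_1)\iint f_-\langle v\rangle^2,$$
and $f\ge0$.

If $\tilde f\ge0$ is another solution in the same class, test $D(f-\tilde f)=Q(f-\tilde f,f+\tilde f)$ with $\langle v\rangle^2\operatorname{sgn}(f-\tilde f)$. The same cancellation gives this inequality for $|f-\tilde f|$. Hence $\tilde f=f$.

### Smoothness

Let $q=q_k-1$, and let $L^2_q$ denote the space with weight $\langle v\rangle^q$. On $[t_0,t_1]$, consider the Banach space of functions
$$G\in C_tH^k_xL^2_q\cap L^2_tH^k_xL^2_{q+\gamma/2}\quad\text{with}\quad DG\in L^2_tH^k_xL^2_{q-\gamma/2}.$$
By (3.3), the map $G\mapsto(DG-Q(G,G),G(t_0))$ is smooth on this space.

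Its differential at $f$ is invertible. To see this, repeat the energy estimate of Lemma 8 with the single exponent $q$. The extra top-order term $2Q(f-M,\nabla^jG)$ is absorbed by (3.3) and (6.1). The commutators are controlled by lower derivatives of $G$, since $k\ge2n$.

The Galilean translates $f(t,x+z+(t-t_0)w,v+w)$, with $z,w\in\mathbb R^n$, are solutions. They depend continuously on $(z,w)$ in this space, and their initial data depend smoothly on $(z,w)$. By the inverse function theorem, the solutions depend smoothly on $(z,w)$ too. Hence all derivatives of $f$ in $x$ and in $v_1,\dots,v_n$ belong to $C_tL^2_xL^2_q$.

It remains to prove rapid decay in case (M). Fix $p\ge1$. Let $\phi(E)=E^p$ for $E\le K$, continued by its tangent line. With $E=\langle v\rangle^2$, convexity and conservation of energy give the Povzner-type inequality
$$B\big[\phi(E')+\phi(E_*')-\phi(E)-\phi(E_*)\big]\le C_p\big(E_*\phi(E)+E\phi(E_*)\big),$$
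uniformly in $K$. Gronwall's inequality and the limit $K\to\infty$ bound every $L^1_{x,v}$ moment on $[t_0,t_1]$. Interpolation with the Sobolev bounds shows that $f$ is Schwartz in $v$. The equation then gives smoothness in time. This proves assertion 2 and completes the proof. ∎
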